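\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title{On the Lebesgue measure of sums of Ahlfors-regular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A80 (primary), 11B30, 28A78 (secondary)}
\keywords{Ahlfors-regular sets, arithmetic sums, projections, absolute continuity}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
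\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{ex}[equation]{Example}

\begin{document}

\begin{abstract}
Suppose that $A,B\subset\R$ are Ahlfors-regular sets whose dimensions add up to more than one. We show that $A+\theta B$ has positive Lebesgue measure, and that its natural measure is absolutely continuous, for every $\theta$ outside a set of Hausdorff dimension zero. We also show that a planar Borel set of dimension greater than one has projections of positive length in almost every direction from any Ahlfors-regular set of directions of positive dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\pi_\theta(a,b):=a+\theta b$. The main result of the paper is the following.

\begin{thm}\label{main}
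Let $A,B\subset\R$ be compact Ahlfors-regular sets of dimensions $\alpha$ and $\beta$, where $\alpha+\beta>1$. There is a set $E\subset\R$ with $\Hd E=0$ such that
\[
A+\theta B\ \text{ has positive Lebesgue measure for all }\theta\in\R\setminus E.
\]
Moreover, for these $\theta$ the measure $\pi_\theta(\calH^\alpha|_A\times\calH^\beta|_B)$ is absolutely continuous, with a density in $L^q$ for some $q=q(\theta)>1$.
\end{thm}

If the parameters $\theta$ form a regular set, then the projected set can be arbitrary.

\begin{thm}\label{second}
Let $\Theta\subset\R$ be a compact Ahlfors-regular set of dimension $\tau>0$, and let $F\subset\R^2$ be a Borel set with $\Hd F>1$. Then $\pi_\theta(F)$ has positive Lebesgue measure for $\calH^\tau$ almost every $\theta\in\Theta$.
\end{thm}

Theorem \ref{tech} is a single-scale form of Theorem \ref{main}. We now compare these results with earlier work on general sets, self-similar sets and Ahlfors-regular sets.

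For Borel sets $A,B$ with $\alpha+\beta>1$, Marstrand \cite{Ma} proved that $A+\theta B$ has positive measure for almost every $\theta$. Falconer \cite{Fa} bounded the dimension of the exceptional set by $2-\alpha-\beta$. Sets built from arithmetic progressions, as in \cite[Section 1]{O1}, show that this dimension can be positive.

For self-similar sets, Shmerkin and Solomyak \cite[Theorem E]{SS} proved that the exceptional set has dimension zero. Their method originates in \cite{Sh1}. One writes the measure as a convolution of two factors. The first has full dimension by Hochman's theorem \cite{Ho}, and the second has power Fourier decay. Jin and Sahlsten \cite{JS} have recently treated every $\theta\neq0$, under a Diophantine condition and a stronger hypothesis on the dimensions. These arguments use self-similarity in an essential way. In particular, an Ahlfors-regular measure need not split into convolution factors.

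For Ahlfors-regular sets, Orponen \cite{O1} proved that
\[
\Hd(A+\theta B)\geq\alpha+\beta\cdot\tfrac{1-\alpha}{2-\alpha}
\]
outside a zero-dimensional set of parameters. The right hand side is smaller than $1$ unless $\alpha=1$. Later Orponen \cite{O2} and Wu \cite{Wu} showed that projections of regular planar sets have the expected upper box dimension outside a zero-dimensional set, and the expected packing dimension outside a countable set, respectively. All of these are statements about dimension. For positive measure, we know of no earlier improvement of Falconer's bound that applies to all Ahlfors-regular sets.

The closest predecessor of Theorem \ref{second} is due to Cohen, Shmerkin, Wang and Zakharov \cite[Theorem 1.1]{CSWZ}, who build on a companion paper of Orponen and Shmerkin. They prove that $\Hd\pi_\theta(F)=\min\{\Hd F,1\}$ for $\calH^\tau$ almost every $\theta\in\Theta$, and more generally for uniformly perfect measures of directions. Theorem \ref{second} adds the positive-measure half of Marstrand's theorem for Ahlfors-regular directions. Its proof uses their discretised estimate. The proof of Theorem \ref{main} does not.

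Theorem \ref{main} is sharp in several respects. If $\alpha+\beta=1$ and $\alpha,\beta>0$, then $A+\theta B$ is a null set for almost every $\theta$, by Besicovitch's projection theorem. The set of parameters for which the measure is singular can be uncountable, even for self-similar sets \cite{NPS}. Finally, positive measure cannot be upgraded to non-empty interior.

\begin{ex}
Let $M\geq2$ be an integer, $N:=100M$, and $\alpha:=\log M/\log N$. Note that $\alpha\to1$ as $M\to\infty$. The set $B:=\exp\{\sum_{j\geq1}c_jN^{-j}:c_j=0,\dots,M-1\}$ is $\alpha$-regular. We construct $A\subset[0,1]$ by giving each interval of generation $n$, of length $N^{-2n}$, exactly $M^2$ non-overlapping children. Every such set is $\alpha$-regular.

List, each infinitely often, the pairs $(q,H)$ where $q\in\mathbb{Q}$ and $H$ is a closed interval with rational endpoints and $0<|H|\leq d:=\dist(q,H)$. At step $n$, take the $n$th pair and the integer $k$ with $N^{-2n-1}<10dN^{-k}\leq N^{-2n}$. If $I\subset H$ has generation $n$, then
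\[
\{a\in I:\log|a-q|\in N^{-k}(\Z+[0,\tfrac14])\}
\]
contains disjoint intervals of lengths at least $2N^{-2n-2}$ and total length at least $|I|/16$. Place the children of $I$ inside them.

If $a\in A$ is interior to $H$ and $b\in B$, then $\log(|a-q|/b)\in N^{-k}(\Z+[-\tfrac1{100},\tfrac14])$ for all large $k$ in an infinite set depending only on $(q,H)$. By the Lebesgue density theorem this confines $(q-a)/b$ to a null set. So for almost every $\theta$, the set $A+\theta B$ contains no rational number.
\end{ex}

Our proof gives an exponent $q$ close to $1$, and leaves the following open.

\begin{question}
Does Theorem \ref{main} hold with $q=2$?
\end{question}

\subsection{Proof outline}
Put $s:=\alpha+\beta$, and let $\mu$ be the natural measure on $A\times B$. We show that the Littlewood--Paley pieces of $\pi_\theta\mu$ decay exponentially in $L^1$. Divide the scales into blocks of ratio $\Delta$. The projection of a square is the sum of the projections of its subsquares, and only subsquares in a common fibre of $\pi_\theta$ interact. Suppose that the fibres have the expected cardinality $\Delta^{1-s}$, after removing a small part of $\mu$ as in \cite{KS,GIOW}. Then Cauchy--Schwarz in every block gives an $L^2$ bound of size roughly $1$.

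To gain more, we average over small changes of $\theta$. Such a change essentially translates the contribution of each subsquare by an amount proportional to its height. This produces cancellation, unless the heights in a fibre have many large Fourier coefficients. Gains of this type from pairs of dual scales go back to Dolgopyat's method, see \cite{DJ}. Here they take the place of the convolution factor with Fourier decay in \cite{Sh1}.

We therefore need two facts about typical fibres: they are not too large, and on average they have few large Fourier coefficients. Both follow from one sumset estimate. Informally, it says that if $V$ is an approximate group in the direction of the fibres, then
\[
N_\delta((A\times B)+V)\gtrapprox N_\delta(A\times B)\cdot N_\delta(V)^{2-s}.
\]
To prove it, we take a worst counterexample and enlarge $V$ to the largest planar approximate group that does not increase the sumset. We then compare two directions at distance $\delta^{1/2}$, as is done in \cite{O1,Wu}. Extremality forces many points of $A\times B$ into one translate of the intersection of the two groups. This intersection is small, because the directions differ. Shmerkin's inverse theorem \cite{Sh2} shows that it cannot hold so many points of a regular product. The enlargement of $V$ was suggested by Wong sequences in linear algebra, see \cite{IKQS}.

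\subsection{Notation}
We write $\#X$ for cardinality, $|X|$ for Lebesgue measure, and $N_\delta(X)$ for the number of dyadic $\delta$-cubes meeting $X$. Dyadic cubes are half-open, and $\ell(Q)$ is the side length of $Q$. The open ball of radius $r$ centred at the origin is $\B_r$. We put $e(x):=e^{2\pi ix}$ and $\hat\varrho(\xi):=\int e(\xi x)\,d\varrho(x)$. Constants implicit in $\lesssim$ and $\sim$ may depend on fixed parameters, but never on the scale.

\section{Definitions and two lemmas}

A non-empty compact set $A\subset\R$ is \emph{Ahlfors-regular of dimension $\alpha$} if $\calH^\alpha(A\cap B(x,r))\sim r^\alpha$ for $x\in A$ and $0<r\leq1$. A set $A\subset[0,1)$ is \emph{upper $(\alpha,\bC)$-regular} if $N_r(A\cap I)\leq\bC(|I|/r)^\alpha$ for all dyadic intervals $I$ and all dyadic $r\leq|I|$.

Until the end of Section \ref{s:prop}, we fix
\[
1\geq\alpha\geq\beta>0,\qquad s:=\alpha+\beta>1,\qquad\bC\geq1,\qquad\tau\in(0,1].
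\]

\begin{definition}[Regular products and blow-ups]
A \emph{regular product} is a Borel set $K=A\times B\subset[0,1)^2$, where $A$ is upper $(\alpha,\bC)$-regular and $B$ is upper $(\beta,\bC)$-regular. It is \emph{at scale $\delta$} if $\delta$ is dyadic and $K\subset\delta\Z^2$.

Given a set $X$, a dyadic square $Q$ and a dyadic $\rho\leq1$, rescale $X\cap Q$ by the homothety taking $Q$ to $[0,1)^2$. Let $X^{Q,\rho}$ be the set of lower left corners of the dyadic $\rho$-squares meeting the rescaled set. For $Q=[0,1)^2$ we write $X^\rho$. If $K$ is a regular product, then $K^{Q,\rho}$ is a regular product at scale $\rho$, with the same constants.
\end{definition}

\begin{definition}[Fibres]
Let $K$ be a regular product at scale $\delta$, let $\theta\in[0,1)$, and put $\bar\theta:=\delta\lfloor\theta/\delta\rfloor$. The \emph{fibres} of $K$ in direction $\theta$ are the non-empty sets $T=K\cap\pi_{\bar\theta}^{-1}(I)$, where $I$ is a dyadic $\delta$-interval. They form a partition $\calT_\theta(K)$ of $K$ into at most $2/\delta$ sets. We write
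\[
\widehat T(\zeta):=\frac1{\#T}\sum_{(a,b)\in T}e(\zeta b).
\]
\end{definition}

Fix a smooth $\psi$, supported in $\{\tfrac12\leq|\xi|\leq2\}$, with $\sum_{n\in\Z}\psi(2^{-n}\xi)=1$ for $\xi\neq0$. Let $\Lambda_n$ be the Fourier multiplier with symbol $\psi(2^{-n}\xi)$.

\begin{lemma}\label{orth}
Let $\Psi$ be convolution with $\phi\in L^2(\R)$. Let $\varrho_i$ be finitely many complex measures with $\sum\|\varrho_i\|\lesssim1$, supported in intervals whose $r$-neighbourhoods have bounded overlap. Then
\[
\Big\|\Psi\sum_i\varrho_i\Big\|_2^2\lesssim\sum_i\|\Psi\varrho_i\|_2^2+\int_{|x|>r}|\phi|^2.
\]
\end{lemma}

\begin{proof}
Write $\phi=\phi_1+\phi_2$ with $\phi_1:=\phi\mathbf1_{[-r,r]}$. The functions $\phi_1*\varrho_i$ have boundedly overlapping supports, and $\sum_i\|\phi_2*\varrho_i\|_2\lesssim\|\phi_2\|_2$.
\end{proof}

The next lemma describes the effect of averaging over a short interval of directions. We denote by $b_Q$ the height of the bottom side of a square $Q$.

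\begin{lemma}\label{step}
Let $\Psi$ be a Fourier multiplier with a bounded symbol supported in a bounded set $\Xi$. Let $\nu'$ be a finite measure on an interval $J$, and let $\calQ$ be a finite family of dyadic $r$-squares. Assume that for all $\xi\in\Xi$ we have $r|J||\xi|\lesssim1$ and
\begin{equation}\label{sieve}
\int\Big|\sum_{Q\in\calQ}x_Q\,e(\xi\theta b_Q)\Big|^2d\nu'(\theta)\leq M\sum_{Q\in\calQ}|x_Q|^2,\qquad(x_Q)\in\mathbb{C}^{\calQ}.
\end{equation}
Put $\varphi(a,b):=(b-b_Q)/r\in[0,1]$ for $(a,b)\in Q\in\calQ$. Then, for every complex measure $\varrho$ on $\cup\calQ$ and every $\theta_0\in J$,
\[
\int\|\Psi\pi_\theta\varrho\|_2^2\,d\nu'(\theta)\lesssim M\sum_{j\geq0}2^{-j}\sum_{Q\in\calQ}\|\Psi\pi_{\theta_0}(\varphi^j\varrho|_Q)\|_2^2.
\]
\end{lemma}

\begin{proof}
Let $f_{j,Q}$ be the Fourier transform of $\pi_{\theta_0}(\varphi^j\varrho|_Q)$. Taylor expansion gives
\[
\widehat{\pi_\theta\varrho}(\xi)=\sum_{j\geq0}\frac{(2\pi ir\xi(\theta-\theta_0))^j}{j!}\sum_{Q\in\calQ}e(\xi(\theta-\theta_0)b_Q)f_{j,Q}(\xi).
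\]
For $\xi\in\Xi$, the coefficients in the outer sum are $\lesssim2^{-j}$. Apply Cauchy--Schwarz in $j$, then \eqref{sieve}, and finally Plancherel's theorem.
\end{proof}

\section{Single-scale version of the main theorem}

\begin{thm}\label{tech}
There are $\eta>0$ and $n_0$, depending only on $\alpha,\beta,\bC,\tau$, with the following property for $n\geq n_0$. Let $\mu$ be a measure carried by a regular product $K$, with $\mu(Q)\leq\bC\ell(Q)^s$ for all dyadic squares $Q$. Let $\nu$ be a probability measure on $[0,1)$ with $\nu(I)\leq2^{\eta n}|I|^\tau$ for all intervals $I$. Then
\[
\int\|\Lambda_n\pi_\theta\mu\|_1\,d\nu(\theta)\leq2^{-\eta n}.
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{tech}]
Since $A+\theta B=\theta(B+\theta^{-1}A)$, we may assume $\alpha\geq\beta$. Replacing $B$ by the countably many sets $\pm2^jB$, we need only consider $\theta\in[0,1)$. After translations and a common dilation, $A,B\subset[0,1)$. Put $\mu:=\calH^\alpha|_A\times\calH^\beta|_B$.

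Let $E$ be the Borel set of $\theta\in[0,1)$ for which $\|\Lambda_n\pi_\theta\mu\|_1$ does not decay exponentially in $n$. If $\Hd E>0$, then Frostman's lemma gives $\tau>0$ and a probability measure $\nu$ on $E$ with $\nu(I)\lesssim|I|^\tau$. By Theorem \ref{tech}, $\sum_{n\geq0}2^{\eta n/2}\|\Lambda_n\pi_\theta\mu\|_1<\infty$ for $\nu$ almost every $\theta$, which is absurd. So $\Hd E=0$.

If $\theta\notin E$, then $\|\Lambda_n\pi_\theta\mu\|_q^q\lesssim2^{(q-1)n}\|\Lambda_n\pi_\theta\mu\|_1$ decays exponentially for some $q>1$. Hence $\pi_\theta\mu\in L^q$, and its support $A+\theta B$ has positive measure.
\end{proof}

\subsection{Proof of Theorem \ref{tech}}
We deduce the theorem from the following description of typical fibres, which is proved in Section \ref{s:prop}.

\begin{proposition}\label{mainProp}
For every $\epsilon>0$, the following holds for all small enough $c>0$. Let $K$ be a regular product at scale $\delta\leq c$. There is a union $E(K)$ of dyadic $\delta$-intervals with $\calH^\tau_\infty(E(K))\leq\delta^c$ such that, for all $\theta\in[0,1)\setminus E(K)$:
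\begin{itemize}
\item[(i)] the fibres $T\in\calT_\theta(K)$ with $\#T>\delta^{1-s-\epsilon}$ contain at most $\delta^{c-s}$ points in total;
\item[(ii)] at most $\delta^{-\epsilon}$ unit intervals are needed to cover the set
\[
\Big\{\zeta\in[0,\delta^{-1}]:\sum_{T\in\calT_\theta(K)}\#T\cdot|\widehat T(\zeta)|^2>\delta^{c-s}\Big\}.
\]
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{tech}]
\emph{Step 1: constants.} Let $c\leq\tau/4$ be given by Proposition \ref{mainProp} for $\epsilon=\tau/4$. Put $N:=\lceil240/(c\tau)\rceil$, and let $c'\leq c$ be given by the proposition for $\epsilon=1/N$. Set
\[
\eta:=c'/(4N),\qquad\Delta:=2^{-\lfloor n/N\rfloor}.
\]
Thus $2^n\sim\Delta^{-N}$ and $2^{\eta n}\sim\Delta^{-c'/4}$.

Let $Q_k(z)$ be the dyadic square of side $\Delta^k$ containing $z$. Let $J_k(\theta)$ be the dyadic interval of length $\Delta^{N-1-k}$ containing $\theta$. A \emph{level} is an integer $0\leq k\leq N-3$. The points of $K^{Q,\Delta}$ correspond to subsquares of $Q$, which we call its \emph{children}. For $z\in K$, let $T_k(z,\theta)\in\calT_\theta(K^{Q_k(z),\Delta})$ be the fibre containing the child $Q_{k+1}(z)$.

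\emph{Step 2: initial pruning.} Call $(z,\theta)$ \emph{admissible at level $k$} if $\theta$ lies outside both exceptional sets of $K^{Q_k(z),\Delta}$, and
\[
\#T_k(z,\theta)\leq\Delta^{1-s-1/N}.
\]
Let $\mu_\theta$ be the restriction of $\mu$ to those $z$ for which $(z,\theta)$ is admissible at all levels. By Proposition \ref{mainProp}(i),
\begin{equation}\label{prune}
\int\|\mu-\mu_\theta\|\,d\nu(\theta)\lesssim\Delta^{3c'/4}.
\end{equation}

Say that $\theta$ \emph{branches at level $k$} if $\nu(J_{k-1}(\theta))\leq\Delta^{\tau/2}\nu(J_k(\theta))$. Let $\Theta$ be the set of $\theta$ with $\nu(J_{k-1}(\theta))\geq\Delta^2\nu(J_k(\theta))$ for all $0\leq k\leq N-1$. Then $\nu(\Theta^c)\leq N\Delta$. If $\theta\in\Theta$ branches at $m$ levels, then
\[
\Delta^{4+2m+\tau N/2}\leq\nu(J_{-1}(\theta))\leq\Delta^{\tau N-1},
\]
so $m\geq\tau N/5$.

Fix a smooth $\chi$ supported in $[-1,1]$ whose integer translates sum to $1$. For $\lambda\in\Z$, let $\Psi_\lambda$ be the multiplier with symbol $\chi(\Delta^{N-1}\xi-\lambda)$. Then $\Lambda_n=\Lambda_n\sum_\lambda\Psi_\lambda$, with the sum restricted to $|\lambda|\sim\Delta^{-1}$. The kernels of $\Lambda_n$ and $\Psi_\lambda$ are bounded in $L^1$. By \eqref{prune}, it suffices to fix one such $\lambda$, write $\Psi:=\Psi_\lambda$, and prove
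\begin{equation}\label{goal}
\int_\Theta\|\Psi\pi_\theta\mu_\theta\|_1\,d\nu(\theta)\lesssim\Delta^2.
\end{equation}

\emph{Step 3: resonant fibres.} Let $k$ be a level, let $Q$ be a dyadic square of side $\Delta^k$, and let $J$ be a dyadic interval of length $\Delta^{N-1-k}$ with $\nu(J)>0$. Let $\nu_J'$ be the restriction of $\nu/\nu(J)$ to the points of $J$ which branch at level $k$. It gives mass $\lesssim\Delta^{\tau/2}$ to intervals of length $\Delta|J|$. The fibres of $K^{Q,\Delta}$ are the same for all directions in $J$. Call such a fibre $T$ \emph{resonant for $J$} if
\[
R_J(T):=\iint\Big|\widehat T\Big(\lambda\frac{\theta-\theta'}{|J|}\Big)\Big|^2d\nu_J'(\theta)\,d\nu_J'(\theta')>\Delta^{c/2}.
\]
Suppose that $J$ avoids the exceptional sets of $K^{Q,\Delta}$. By Proposition \ref{mainProp}(ii) and the $\Delta^{-1}$-periodicity of $\widehat T$,
\[
\sum_T\#T\cdot R_J(T)\lesssim\Delta^{c-s}+\Delta^{-s}\cdot\Delta^{-\tau/4}\cdot\Delta^{\tau/2}\lesssim\Delta^{c-s}.
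\]
So $Q$ has $\lesssim\Delta^{c/2-s}$ children in resonant fibres, and $\lesssim\Delta^{-s}$ children altogether.

Fix $\theta\in\Theta$. Multiplying these counts over the levels, we see that the set of $z$ for which $T_k(z,\theta)$ is resonant for $J_k(\theta)$ at $\tau N/10$ or more levels has $\mu_\theta$ measure $\lesssim\Delta^{c\tau N/20}\leq\Delta^{12}$. This set is negligible in \eqref{goal}. Let $S(z,\theta)$ be the set of levels at which $\theta$ branches and $T_k(z,\theta)$ is not resonant. The remaining points $z$ satisfy $\#S(z,\theta)\geq\tau N/10$.

\emph{Step 4: induction on levels.} Fix a set $S$ of at least $\tau N/10$ levels. There are at most $2^N$ choices. Let $w_k(z,\theta)$ be the indicator of the event that $(z,\theta)$ is admissible at level $k$, and that $k$ belongs either to both of $S(z,\theta)$ and $S$, or to neither. This function depends only on $Q_k(z)$, $T_k(z,\theta)$ and $J_{k-1}(\theta)$. For $0\leq k\leq N-2$ and a dyadic square $Q$ of side $\Delta^k$, put
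\[
\calE_k(Q):=\sup_h\int\big\|\Psi\pi_\theta\big(h\,w_k(\cdot,\theta)\cdots w_{N-3}(\cdot,\theta)\,\mu|_Q\big)\big\|_2^2\,d\nu(\theta).
\]
The supremum is over Borel functions $h=h(z)$ with $|h|\leq1$. We claim that, for every level $k$,
\begin{equation}\label{rec}
\calE_k(Q)\lesssim\Delta^{1-s-1/N}\,\Delta^{(c/4)\mathbf1_S(k)}\sum_{Q'\text{ child of }Q}\calE_{k+1}(Q')+\Delta^{10N}.
\end{equation}

The kernel of $\Psi$ decays rapidly beyond the scale $\Delta^{N-1}$, and $\Delta^{k+1}\geq\Delta^{N-2}$. So Lemma \ref{orth} allows us to treat each fibre $T$ separately, at the cost of the last term in \eqref{rec}. Only fibres with $\#T\leq\Delta^{1-s-1/N}$ contribute. If $k\notin S$, then \eqref{rec} follows from Cauchy--Schwarz over the children in $T$.

Let $k\in S$, and fix $J$ as in Step 3. Now only branching directions and non-resonant fibres contribute. Let $T$ be a non-resonant fibre, with heights $b_p\in[0,1)$, $p\in T$. Write $\theta=\inf J+|J|t$, and consider the operator
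\[
U\colon\ell^2(T)\to L^2(\nu_J'),\qquad Ux(\theta):=\sum_{p\in T}x_p\,e(\lambda tb_p).
\]
Bounding $UU^*$ by its Hilbert--Schmidt norm gives
\[
\|U\|^2\leq\#T\cdot R_J(T)^{1/2}\leq\Delta^{c/4}\#T.
\]
Up to a constant, this bound survives if $\lambda$ is replaced by any $\lambda'$ with $|\lambda'-\lambda|\leq1$: expand $e((\lambda'-\lambda)tb_p)$ in a power series. The child corresponding to $p$ has height $b_Q+\Delta^kb_p$. Moreover, $e(\xi\theta(b_Q+\Delta^kb_p))$ equals $e(\Delta^{N-1}\xi tb_p)$ up to unimodular factors which, for fixed $\xi$, depend only on $\theta$ or only on $p$. Hence \eqref{sieve} holds for the children in $T$, with $\nu'=\nu_J'$ and $M\lesssim\Delta^{c/4}\#T$.

The functions $w_{k+1},\dots,w_{N-3}$ do not depend on $\theta\in J$. We may therefore apply Lemma \ref{step} with $r=\Delta^{k+1}$ to the restriction of $hw_{k+1}\cdots w_{N-3}\,\mu$ to the children in $T$. Integrate the conclusion over $\theta_0\in J$ with respect to $\nu$, and sum over $T$ and $J$. Since $|\varphi^jh|\leq1$, this proves \eqref{rec}.

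\emph{Step 5: conclusion.} For squares of side $\Delta^{N-2}$ we have $\calE_{N-2}(Q)\lesssim\Delta^{1-N}\mu(Q)^2$. These numbers add up to $\lesssim\Delta^{1-N+(N-2)s}$. Iterating \eqref{rec} gives
\[
\calE_0([0,1)^2)\lesssim\Delta^{(c/4)\#S-2}+\Delta^N\lesssim\Delta^4.
\]
The functions in the definition of $\calE_0$ have $L^1$ norm $\lesssim\Delta^2$ outside $[-1,3]$. So \eqref{goal} follows from Cauchy--Schwarz, after summing over $S$.
\end{proof}

\section{Proof of Proposition \ref{mainProp}}\label{s:prop}

\subsection{Approximate groups}\label{s:groups}
We will argue by contradiction along sequences. Unless a single scale is specified, all objects depend on a suppressed index $n$, and $\delta=\delta_n\to0$. We pass to a subsequence whenever we need a limit to exist. The notation $x\lessapprox y$ means $x\leq\delta^{-o(1)}y$, and $x\approx y$ means $x\lessapprox y\lessapprox x$. When such a bound is stated for a family of objects, it is uniform over the family.

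For non-empty bounded sets in $\R^d$, $d\in\{1,2\}$, put
\[
\dim X:=\lim\frac{\log N_\delta(X)}{\log(1/\delta)}.
\]
Define $\dim(X/G)$ in the same way, using the number of translates of $G$ needed to cover $X$. Write $X\prec G$ if $\dim(X/G)=0$, and $G\simeq H$ if $G\prec H\prec G$. A subset $X'\subset X$ is \emph{dense} if $\dim X'=\dim X$.

An \emph{$M$-approximate group} is a bounded open set $G=-G\ni0$ such that $2G:=G+G$ is covered by $M$ translates of $G$. For brevity, a \emph{group} is a sequence of $M$-approximate groups with $M\lessapprox1$ and $\B_\delta\prec G\prec\B_1$. We write $G\wedge H:=2G\cap2H$. Groups matter only up to $\simeq$. Replacing $G$ by $(G+\B_\delta)\wedge\B_1$, we can always assume $\B_\delta\subset G\subset\B_2$.

\begin{lemma}\label{calc}
Let $G,H$ be groups.
\begin{itemize}
\item[(a)] $G+H$ and $G\wedge H$ are groups. We have $X\prec G\wedge H$ if and only if $X\prec G$ and $X\prec H$.
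\item[(b)] $\dim(X+G)=\dim(X/G)+\dim G$. In particular, if $G\prec H$ and $\dim G=\dim H$, then $G\simeq H$.
\item[(c)] $\dim(G+H)+\dim(G\wedge H)=\dim G+\dim H$.
\end{itemize}
\end{lemma}

\begin{proof}
The intersection of a translate of $G$ with a translate of $H$ lies in a translate of $G\wedge H$. This gives (a). For (b), take a maximal disjoint family of sets $x+G$ with $x\in X$, and note that the corresponding sets $x+2G$ cover $X$. Part (c) follows from
\[
|G||H|\leq|G+H|\,|G\wedge H|\leq|3G||3H|.
\]
Indeed, $\mathbf1_G*\mathbf1_H\leq|G\wedge H|\leq\mathbf1_{3G}*\mathbf1_{3H}$ on $G+H$, and we can integrate.
\end{proof}

Cosets are replaced by cells of partitions. A \emph{$G$-partition} is a partition of $\R^2$ such that every translate of $G$ meets $\lessapprox1$ cells, and every cell lies in a translate of one fixed group $G'\simeq G$. To construct one, take a maximal disjoint family $\{x_j+G\}$ and choose cells between $x_j+G$ and $x_j+2G$. The dyadic $\rho$-squares form a $\B_\rho$-partition. The common refinement of a $G$-partition and an $H$-partition is a $(G\wedge H)$-partition.

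Given finitely many partitions, call $P\subset\delta\Z^2\cap[0,1)^2$ \emph{uniform} if the following holds for every common refinement of one or more of them: the non-empty intersections of $P$ with the cells all have $\approx$ the same cardinality. Every $P$ has a dense uniform subset. Indeed, first pigeonhole so that, in each refinement, the cells meeting the remaining set originally held the same number of points up to a factor $2$. Then repeatedly delete any cell which retains less than a $(\log1/\delta)^{-q}$ fraction of its original points, where $q$ is a large constant.

Let $P$ be uniform for a $G$-partition and an $H$-partition, and let $D$ be a cell of the latter meeting $P$. Counting points gives
\begin{equation}\label{chain}
\dim((P\cap D)/G)=\dim(P/(G\wedge H))-\dim(P/H).
\end{equation}
Suppose that $P$ is also uniform for a $(G+H)$-partition. Then $D$ meets $\lessapprox1$ of its cells, and applying \eqref{chain} to them yields
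\begin{equation}\label{submod}
\dim(P/(G\wedge H))-\dim(P/H)\leq\dim(P/G)-\dim(P/(G+H)).
\end{equation}

\subsection{Tools from additive combinatorics}
In this subsection, $\|\cdot\|_2$ is the $\ell^2$ norm on $\delta\Z^d$. The first tool is the asymmetric Balog--Szemer\'edi--Gowers theorem of Tao and Vu \cite[Section 2.6]{TV}, stated in our notation.

\begin{thm}\label{bsg}
Let $X,Y\subset\delta\Z^d$ be non-empty sets of bounded diameter with $\|\mathbf1_X*\mathbf1_Y\|_2^2\gtrapprox\#X(\#Y)^2$. Then there are a group $H$ and dense subsets $X'\subset X$, $Y'\subset Y$ such that $\dim(X'+H)=\dim X$ and $Y'\prec H$.
\end{thm}

By Cauchy--Schwarz, the hypothesis holds if a dense set of pairs in $X\times Y$ has its sums in a set of dimension at most $\dim X$. The second tool is part of Shmerkin's inverse theorem \cite[Theorem 2.1]{Sh2}.

\begin{thm}\label{inverse}
Given $\epsilon>0$ and $m_0$, there are $\kappa>0$ and $m\geq m_0$ with the following property for $\delta=2^{-mk}$ and $k$ large. Let $\eta_1,\eta_2$ be probability measures on $\delta\Z\cap[0,1)$ with $\|\eta_1*\eta_2\|_2\geq\delta^\kappa\|\eta_1\|_2$. After translating them by elements of $\delta\Z$, one can find non-empty sets $U_i\subset\spt\eta_i$ with $\eta_2(U_2)\geq\delta^\epsilon$, and integers $R_j^i$ for $0\leq j<k$, such that:
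\begin{itemize}
\item $N_{2^{-m(j+1)}}(U_i\cap I)=R_j^i$ for every dyadic interval $I$ of length $2^{-mj}$ meeting $U_i$;
\item for each $j$, either $R_j^2=1$ or $R_j^1\geq2^{(1-\epsilon)m}$.
\end{itemize}
\end{thm}

Let $L_\theta^\delta:=\{z\in\B_1:|\pi_\theta(z)|<\delta\}$, where $\theta\in[0,1)$. This is a group. The next lemma says that regular sets occupy a small part of any group.

\begin{lemma}\label{porous}
\begin{itemize}
\item[(a)] Let $S\subset\delta\Z$ be upper $(t,\bC)$-regular, where $t\in(0,1]$. If $H\subset\R$ is a group and $S\prec H$, then $\dim S\leq t\dim H$.
\item[(b)] Let $S$ be a subset of a regular product at scale $\delta$. If $H\subset\R^2$ is a group, $S\prec H$, and $h:=\dim(H\wedge L_\theta^\delta)$, then
\[
\dim S\leq\alpha(\dim H-h)+\beta h.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $X:=\delta\Z\cap(H+\B_\delta)$, so that $\#(X+S)\lessapprox\#X$. The uniform measures $\eta_1$ on $X$ and $\eta_2$ on $S$ then satisfy $\|\eta_1*\eta_2\|_2\gtrapprox\|\eta_1\|_2$. Fix $\epsilon>0$ and a large $m_0$. After translations and a bounded dyadic rescaling, Theorem \ref{inverse} applies. Upper regularity gives $R_j^2\leq2^{(t+\epsilon)m}$. If $q$ indices satisfy $R_j^2>1$, then
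\[
\delta^\epsilon\#S\lesssim2^{(t+\epsilon)mq}\qquad\text{and}\qquad\#X\geq2^{(1-\epsilon)mq}.
\]
Let $\epsilon\to0$.

(b) We may assume that $S$ lies in one translate of $H$. Let $H_1:=\{a:(a,0)\in2H\}$, and let $H_2$ be the projection of $H$ to the second coordinate. Both are groups in $\R$. Since $|H_1||H_2|\leq|3H|$, we have $\dim H_1+\dim H_2\leq\dim H$. Also $\dim H_2\geq h$. The heights of the points of $S$ lie in a translate of $H_2$, and each horizontal section of $S$ lies in a translate of $H_1$. So (a) gives $\dim S\leq\alpha\dim H_1+\beta\dim H_2$. Now use $\alpha\geq\beta$.
\end{proof}

\begin{lemma}\label{spec}
Fix $\epsilon>0$, and let $\omega$ be a probability measure on $\delta\Z\cap[-1,1]$. Assume that $|\hat\omega|\gtrapprox1$ on a subset of $[0,\delta^{-1}]$ whose covering requires $\gtrapprox\delta^{-\epsilon}$ unit intervals. Then there are a group $H\subset\R$ and $y\in\R$ with $\dim H\leq1-\epsilon$ and $\omega(y+H)\gtrapprox1$.
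\end{lemma}

\begin{proof}
Since $\hat\omega$ is $2\pi$-Lipschitz, $|\hat\omega|\gtrapprox1$ on a set of measure $\gtrapprox\delta^{-\epsilon}$. If $k\to\infty$ slowly enough, then
\[
\|\omega^{*k}\|_2^2=\delta\int_0^{1/\delta}|\hat\omega|^{2k}\gtrapprox\delta^{1-\epsilon}.
\]
The norms $\|\omega^{*j}\|_2\leq1$ are non-increasing in $j$. So for some $1\leq j<k$, the measure $\varrho:=\omega^{*j}$ satisfies $\|\varrho*\omega\|_2\gtrapprox\|\varrho\|_2$ and $\|\varrho\|_2^2\gtrapprox\delta^{1-\epsilon}$.

By dyadic pigeonholing, there are sets $X$ and $Y$, on which $\varrho$ and $\omega$ respectively are constant up to a factor $2$, with $\|\varrho|_X*\omega|_Y\|_2\gtrapprox\|\varrho\|_2$. Young's inequality gives $\omega(Y)\gtrapprox1$ and $\|\varrho|_X\|_2\gtrapprox\|\varrho\|_2$. It follows that $\#X\lessapprox\delta^{\epsilon-1}$, and that $X,Y$ satisfy the hypothesis of Theorem \ref{bsg}. The resulting group has the required properties.
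\end{proof}

\subsection{Profiles and generic directions}
The following definitions are made at a single scale. Let $K$ be a regular product at scale $\delta\leq\frac12$, let $\theta\in[0,1)$ and $\emptyset\neq P\subset K$, and let $\B_\delta\subset G\subset\B_2$. The \emph{profile} of $(\theta,P,G)$ is the vector $(\sigma,g,v)$ determined by
\[
N_\delta(G)=\delta^{-g},\qquad N_\delta(G\wedge L_\theta^\delta)=\delta^{-v},\qquad N_\delta(P+G)=\delta^{\sigma-s-(2-s)v}.
\]
For $\bx\in\R^3$ and $\epsilon>0$, consider the triples in which $\#P\geq\delta^{\epsilon-s}$, $G$ is a $\delta^{-\epsilon}$-approximate group, and the profile is within distance $\epsilon$ of $\bx$. Let $E(K,\bx,\epsilon)$ be the union of the dyadic $\delta$-intervals containing the direction $\theta$ of some such triple.

Call $\bx$ \emph{attainable} if, for every $\epsilon>0$, there is a regular product $K$ at some scale $\delta\leq\epsilon$ with $\calH^\tau_\infty(E(K,\bx,\epsilon))\geq\delta^\epsilon$. The attainable vectors form a compact set. Here is the sumset estimate mentioned in the outline.

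\begin{proposition}\label{sumset}
Every attainable vector $(\sigma,g,v)$ satisfies $\sigma\leq0$.
\end{proposition}

For each non-attainable $\bx$, fix an $\epsilon(\bx)>0$ for which the definition fails. Cover the non-attainable vectors by countably many balls $B(\bx_i,\epsilon(\bx_i)/2)$, and put
\[
E_j(K):=\bigcup_{i\leq j}E(K,\bx_i,\epsilon(\bx_i)).
\]
There are constants $c_j>0$ such that
\begin{equation}\label{small}
\calH^\tau_\infty(E_j(K))\leq\delta^{c_j}\quad\text{for all regular products $K$ at scales }\delta\leq c_j.
\end{equation}

We now return to sequences. Call $\theta$ \emph{generic for $K$} if, for each $j$, we have $\theta\notin E_j(K)$ for all large $n$. Call $P\subset K$ \emph{large} if $\dim P=s$. For a group $G$, the limiting profile of $(\theta,P,G)$ is given by $g=\dim G$, $v=\dim(G\wedge L_\theta^\delta)$ and
\begin{equation}\label{score}
\sigma=s+(2-s)v-\dim(P+G)=s+(2-s)v-g-\dim(P/G).
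\end{equation}
By construction, \emph{if $\theta$ is generic and $P$ is large, then this profile is attainable}.

\begin{proof}[Proof of Proposition \ref{mainProp}, assuming Proposition \ref{sumset}]
The conclusion becomes weaker as $c$ decreases. Suppose that it fails for all $c$. Test it with $c=\min\{c_n,1/n\}$ and $E(K)=E_n(K)$. We obtain a sequence of regular products $K$ and a generic $\theta$ violating (i) or (ii), where $\delta^c\approx1$.

Suppose that (i) fails. The union $P$ of the fibres in (i) is large, and it consists of $\lesssim\delta^{\epsilon-1}$ fibres. For $G=L_\theta^\delta$ we get $v=1$ and $\dim(P+G)\leq2-\epsilon$. So $\sigma\geq\epsilon$, a contradiction.

Suppose that (ii) fails. Then $K$ is large. Choose $(a,b)\in K$ uniformly at random, and then $(a',b')$ uniformly from the same fibre. The law $\omega$ of $b-b'$ satisfies
\[
\hat\omega(\zeta)=\frac1{\#K}\sum_T\#T\cdot|\widehat T(\zeta)|^2.
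\]
Let $H$ and $y$ be given by Lemma \ref{spec}. In each fibre, fix the point $(a',b')$ which maximises the number of points $(a,b)$ of that fibre with $b-b'\in y+H$. Let $P$ consist of all these points $(a,b)$. Then $\#P\geq\omega(y+H)\#K$, so $P$ is large. It is covered by $\lesssim\delta^{-1}$ translates of the group
\[
G:=\{(-\theta x,x):x\in H\}+\B_\delta.
\]
Here $g=v=\dim H\leq1-\epsilon$. So \eqref{score} gives $\sigma\geq(s-1)(1-v)>0$, again a contradiction.
\end{proof}

\subsection{Extremal triples}
It remains to prove Proposition \ref{sumset}. We may assume that attainable vectors exist. From now on, $(\sigma,g,v)$ denotes the largest attainable vector in the lexicographic order. We must show that $\sigma\leq0$.

Call $(\theta,P,G)$ \emph{extremal} if $\theta$ is generic, $P$ is large, and the profile equals $(\sigma,g,v)$. Replacing $P$ by a dense subset preserves extremality, since it cannot decrease the first coordinate of the profile.

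\begin{lemma}\label{unique}
If $(\theta,P,G_1)$ and $(\theta,P,G_2)$ are extremal, then $G_1\simeq G_2$.
\end{lemma}

\begin{proof}
We may assume that $P$ is uniform for $G_1$, $G_2$ and $G_1+G_2$. Let $(\sigma_+,g_+,v_+)$ and $(\sigma_-,g_-,v_-)$ be the profiles for $G_1+G_2$ and $G_1\wedge G_2$. Lemma \ref{calc}(c) gives $g_++g_-=2g$. Applied to the groups $G_i\wedge L_\theta^\delta$, it also gives $v_++v_-\geq2v$. By \eqref{submod} and \eqref{score}, $\sigma_++\sigma_-\geq2\sigma$. Both profiles are attainable, so $\sigma_+=\sigma$, and hence $g_+\leq g$. Thus $G_1\simeq G_1+G_2\simeq G_2$.
\end{proof}

\begin{lemma}\label{local}
Let $(\theta,P,G)$ be extremal, and let $\rho=\delta^{t+o(1)}$ be dyadic, where $0<t<1$. Assume that $P$ is uniform for $G$, $G+\B_\rho$ and the dyadic $\rho$-squares. Let $Q$ be a dyadic $\rho$-square meeting $P$, and assume that $\theta$ is generic for $K^\rho$ and $K^{Q,\delta/\rho}$. Then the triples
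\[
(\theta,P^\rho,G+\B_\rho)\qquad\text{and}\qquad\big(\theta,P^{Q,\delta/\rho},\rho^{-1}\cdot(G\wedge\B_\rho)\big)
\]
are extremal at the scales $\rho$ and $\delta/\rho$, respectively.
\end{lemma}

\begin{proof}
Both new sets are large, by uniformity and upper regularity. So the two profiles $(\sigma',g',v')$ and $(\sigma'',g'',v'')$ are attainable. Lemma \ref{calc}(c), applied to $G$ and $\B_\rho$, gives $g=tg'+(1-t)g''$. Apply it also to $G\wedge L_\theta^\delta$ and $\B_\rho$. Since $(G\wedge L_\theta^\delta)+\B_\rho\prec(G+\B_\rho)\wedge L_\theta^\rho$, we get $v\leq tv'+(1-t)v''$. Finally, \eqref{chain} and \eqref{submod} give
\[
\dim(P/G)\geq\dim(P/(G+\B_\rho))+\dim((P\cap Q)/(G\wedge\B_\rho)).
\]
By \eqref{score}, $\sigma\leq t\sigma'+(1-t)\sigma''$. Lexicographic maximality now yields $\sigma'=\sigma''=\sigma$, then $g'=g''=g$, and then $v'=v''=v$.
\end{proof}

\subsection{Pigeonholing a pair of directions}
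Since $(\sigma,g,v)$ is attainable, Frostman's lemma gives a sequence of regular products $K$ and probability measures $\nu$ with $\nu(I)\lessapprox|I|^\tau$, such that the following holds. For $\nu$ almost all $\theta$ there are a large set $P_\theta\subset K$ and a group $G_\theta$ with limiting profile $(\sigma,g,v)$, uniformly in $\theta$. They depend only on the dyadic $\delta$-interval containing $\theta$.

We first make the directions generic for all relevant blow-ups. A \emph{window} is a pair $(Q,\rho)$, where $Q\subset[0,1)^2$ is a dyadic square and $\rho$ is dyadic with $\delta/\ell(Q)\leq\rho\leq\delta^{\tau/10}$. A point $z$ lies in the squares of $\lessapprox1$ windows. By \eqref{small}, for fixed $j$,
\[
\nu\{\theta:\theta\in E_j(K^{Q,\rho})\text{ for some window with }z\in Q\}\lessapprox\delta^{\tau c_j/10}.
\]
Remove $z$ from $P_\theta$ whenever $\theta$ lies in this set, where $j=j(n)\to\infty$. If $j(n)$ grows slowly enough, then we still have $\int\#P_\theta\,d\nu(\theta)\gtrapprox\delta^{-s}$.

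Divide $[0,1)$ into dyadic intervals with a common length in $(\frac12\delta^{\tau/10},\delta^{\tau/10}]$. Those of measure less than $\delta^{\tau/5}$ have total measure $\lesssim\delta^{\tau/10}$. So some interval $J$ satisfies $\nu(J)\geq\delta^{\tau/5}$ and $\int\#P_\theta\,d\nu_J\gtrapprox\delta^{-s}$, where $\nu_J:=\nu|_J/\nu(J)$. By Cauchy--Schwarz,
\[
\iint\#(P_{\theta_1}\cap P_{\theta_2})\,d\nu_J(\theta_1)\,d\nu_J(\theta_2)\gtrapprox\delta^{-s}.
\]
The pairs with $|\theta_1-\theta_2|<\delta^{1/3}$ have measure $\lessapprox\delta^{\tau/3-\tau/5}$. We can therefore fix $\theta_1,\theta_2$ such that $P:=P_{\theta_1}\cap P_{\theta_2}$ is large and
\[
|\theta_1-\theta_2|\sim\Delta,\qquad\text{where $\Delta$ is dyadic and }\tfrac12\delta^{1/3}\leq\Delta\leq\delta^{\tau/10}.
\]
Both directions are generic for $K^{Q,\rho}$ whenever $(Q,\rho)$ is a window with $Q\cap P\neq\emptyset$. In particular, the triples $(\theta_i,P,G_i)$ with $G_i:=G_{\theta_i}$ are extremal.

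Pass to a dense uniform subset of $P$, and apply Lemma \ref{local} with $\rho=\Delta^2$. This allows us to replace $K,P,G_i$ by $K^\rho,P^\rho,G_i+\B_\rho$. So we may assume that $\delta=\Delta^2$. \emph{For the rest of this section, dimensions are normalised by $\log(1/\Delta)$ instead of $\log(1/\delta)$.} Thus $\dim P=2s$ and $\dim\B_\Delta=2$.

Make $P$ uniform for $G_i$, $G_i+\B_\Delta$ and the dyadic $\Delta$-squares. Apply Lemma \ref{local} again, with $\rho=\Delta$. The resulting triples live at scale $\Delta$, where $L_{\theta_1}^\Delta\simeq L_{\theta_2}^\Delta$. So Lemma \ref{unique} shows that
\begin{equation}\label{CF}
C:=G_1+\B_\Delta\simeq G_2+\B_\Delta\qquad\text{and}\qquad F:=G_1\wedge\B_\Delta\simeq G_2\wedge\B_\Delta.
\end{equation}
Put $L_i:=L_{\theta_i}^\delta$, $L:=L_{\theta_1}^\Delta$ and $p:=s+(2-s)v-g-\sigma$. Extremality of the original triples and of the two kinds of localised triples gives
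\begin{equation}\label{data}
\begin{aligned}
\dim G_i&=2g,&\dim(G_i\wedge L_i)&=2v,&\dim(P/G_i)&=2p,\\
\dim C&=2+g,&\dim(C\wedge L)&=2+v,&\dim(P/C)&=p,\\
\dim F&=g,&\dim(F\wedge L_1)&=v,&\dim(P/F)&=s+p.
\end{aligned}
\end{equation}
Also $\dim(P/\B_\Delta)=s$.

\subsection{Comparing the two groups}
By \eqref{data}, a translate of $C$ can contain $\approx\Delta^{p-s}$ points of $K^\Delta$. We now show that the same is true of the smaller group
\[
W:=(G_1\wedge G_2)+\B_\Delta.
\]

\begin{lemma}\label{compare}
There is a set $S\subset K^\Delta$ with $\#S\approx\Delta^{p-s}$ and $S\prec W$.
\end{lemma}

\begin{proof}
Let $P_0\neq\emptyset$ be the intersection of $P$ with a cell of the $C$-partition. Let $\calQ$ be the family of dyadic $\Delta$-squares meeting $P_0$, and put $P_Q:=P_0\cap Q$. By \eqref{chain} and \eqref{data},
\[
\#\calQ\approx\Delta^{p-s}\qquad\text{and}\qquad\dim(P_0/G_i)=p.
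\]
Moreover, each $P_Q$ has $\approx\Delta^{-s}$ points. The $G_1$-partition splits it into $\approx\Delta^{-p}$ \emph{pieces} of $\approx$ equal cardinality, each contained in a translate of a fixed group $\simeq F$.

Let $z_Q\in K^\Delta$ be the corner of $Q$. By \eqref{CF}, after keeping a $\gtrapprox1$ fraction of $\calQ$, there are points $y_1,y_2$ and vectors $u_i(Q)\in G_i$ with
\[
z_Q\in y_i+u_i(Q)+\B_\Delta,\qquad Q\in\calQ,\ i\in\{1,2\}.
\]
Put $U_i:=(P_0+G_i+F)\cap(y_i+\B_{10\Delta})$. Since $P_0+G_i+F$ is covered by $\lessapprox\Delta^{-p}$ translates of $G_i$, we have $\dim(U_i/F)\leq p$. So $\dim(U_i+F)\leq p+g$. Define
\[
X_Q:=P_Q-u_1(Q)+F\qquad\text{and}\qquad u(Q):=u_1(Q)-u_2(Q).
\]
Then $\dim X_Q=p+g$, uniformly in $Q$, and
\[
X_Q\subset U_1,\qquad X_Q+u(Q)\subset U_2.
\]
Each $X_Q$ occupies a $\gtrapprox1$ fraction of the measure of $U_1$. By Cauchy--Schwarz, there are $Q_0\in\calQ$ and $\calQ'\subset\calQ$ with $\#\calQ'\approx\#\calQ$ such that $X:=X_{Q_0}$ satisfies $|X\cap X_Q|\gtrapprox|X|$ for all $Q\in\calQ'$.

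Let $Y:=u(\calQ')+F$. For every $y\in Y$, the set of $x\in X$ with $x+y\in U_2+F$ has measure $\gtrapprox|X|$. After rounding to $\delta\Z^2$, Theorem \ref{bsg} gives a group $H$ and dense subsets $X'\subset X$, $Y'\subset Y$ with
\[
\dim(X'+H)=p+g\qquad\text{and}\qquad Y'\prec H.
\]
Since $Y$ has diameter $\lesssim\Delta$, we may replace $H$ by $H\wedge\B_\Delta$.

We claim that $F\prec H$. The set $Y$ is covered by $\lessapprox N_\delta(Y)/N_\delta(F)$ translates of $F$. One of them contains a subset of $Y'$ of dimension $\dim F$. By Lemma \ref{calc}(a), $\dim(F\wedge H)=\dim F$, and the claim follows.

Let $P'$ be the union of those pieces $P''$ of $P_{Q_0}$ for which $P''-u_1(Q_0)+F$ meets $X'$. There are $\gtrapprox\Delta^{-p}$ such pieces, so $\#P'\approx\Delta^{-s}$. Since $F\prec H$, we have
\[
\dim(P'+H)\leq\dim(X'+H)=p+g\qquad\text{and}\qquad\dim(H\wedge L_1)\geq v.
\]
Rescale $Q_0$ to the unit square. By \eqref{score}, the profile of the rescaled triple $(\theta_1,P',H)$ has first coordinate at least $\sigma$. Its second coordinate is $\dim H$. This profile is attainable, because $\theta_1$ is generic for $K^{Q_0,\Delta}$. Lexicographic maximality gives $\dim H\leq g$.

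Consequently $\dim(u(\calQ')+F)=\dim Y'\leq\dim F$, so $u(\calQ')\prec F\prec G_2$. The set $u_1(\calQ')$ lies in both $G_1$ and $G_2+u(\calQ')$. Hence $u_1(\calQ')\prec G_1\wedge G_2$, and we can take $S:=\{z_Q:Q\in\calQ'\}$.
\end{proof}

\subsection{Conclusion of the proof}
We now use the separation of the two directions to show that $W$ is small. Write
\[
\gamma:=g-v,\qquad\dim W=:2+w,\qquad\dim(W\wedge L)=:2+h.
\]
Thus $w$ and $h$ are the dimensions of $W$ and $W\wedge L$ at scale $\Delta$. We claim that
\begin{equation}\label{three}
h\leq v,\qquad w-h\leq\gamma,\qquad h\leq\gamma.
\end{equation}

For any group $H$, Lemma \ref{calc} gives $\dim(H/L)=\dim H-\dim(H\wedge L)$. The left hand side is monotone in $H$, and it does not change when $\B_\Delta$ is added to $H$. Hence $\dim(G_i/L)=\dim(C/L)=\gamma$. Since $W\prec C$, the first two inequalities in \eqref{three} follow.

For the third, put $G:=G_1\wedge G_2$ and $Z:=G\wedge L$. We have $G\wedge\B_\Delta\simeq F$ and $G+\B_\Delta=W$. So $\dim G=w+g$ and $\dim(G/L)=w-h$, which gives
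\[
\dim Z=g+h.
\]
Both $Z$ and $V_i:=G_i\wedge L_i$ are $\prec G_i\wedge L$, and $\dim(G_i\wedge L)=2g-\gamma=\dim V_i+\gamma$. Two applications of Lemma \ref{calc}(c) give
\[
\dim(Z\wedge V_1\wedge V_2)\geq\dim Z-2\gamma.
\]
On the other hand, $L_1\wedge L_2\prec\B_\Delta$, because $|\theta_1-\theta_2|\sim\Delta$ and $\delta=\Delta^2$. So $V_1\wedge V_2\prec F\wedge L_1$, and the left hand side is at most $v$. Thus $g+h\leq v+2\gamma$, that is, $h\leq\gamma$. This proves \eqref{three}.

Finally, apply Lemma \ref{porous}(b) at scale $\Delta$ to the set $S$ from Lemma \ref{compare}:
\[
\sigma+\gamma+(s-1)v=s-p\leq\alpha(w-h)+\beta h\leq\alpha\gamma+\beta h.
\]
By \eqref{three},
\[
\sigma\leq\beta h-(1-\alpha)\gamma-(s-1)v\leq\big(\beta-(1-\alpha)-(s-1)\big)h=0.
\]
This proves Proposition \ref{sumset}, and with it Proposition \ref{mainProp} and Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{second}}

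After an affine change of coordinates, we may assume that $\Theta\subset[0,1)$, and that $F\cap[0,1)^2$ carries a probability measure $\mu$ with $\mu(Q)\lesssim\ell(Q)^t$ for some $t\in(1,2]$. Let $\nu$ be the normalised measure $\calH^\tau|_\Theta$. As in the proof of Theorem \ref{main}, it suffices to show that
\begin{equation}\label{goal2}
\int\|\Lambda_n\pi_\theta\mu\|_1\,d\nu(\theta)\quad\text{decays exponentially in }n.
\end{equation}

\subsection{Two facts about regular directions}
The first fact is the planar case of \cite[Theorem 1.7]{CSWZ} for one-dimensional Frostman sets. Its hypothesis on the directions holds because Ahlfors-regular measures are spread out, see \cite[Section 2.2]{CSWZ}.

\begin{thm}[Cohen--Shmerkin--Wang--Zakharov]\label{cswz}
For every $\epsilon>0$ there is $\eta>0$ with the following property for small dyadic $\rho$. Let $\emptyset\neq P\subset\rho\Z^2\cap[0,1)^2$ satisfy $\#(P\cap Q)\leq\rho^{-\eta}\ell(Q)\#P$ for all dyadic squares $Q$ with $\ell(Q)\geq\rho$. Then, for $\theta$ outside a set of $\nu$ measure at most $\rho^\eta$, we have $N_\rho(\pi_\theta(P'))\geq\rho^{\epsilon-1}$ whenever $P'\subset P$ and $\#P'\geq\rho^\eta\#P$.
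\end{thm}

It follows that if $\varrho$ is a measure on $[0,1)^2$ with $\varrho(Q)\lesssim\ell(Q)$ whenever $\ell(Q)\geq\rho$, then
\begin{equation}\label{heavy}
(\varrho\times\nu)\{(z,\theta):\pi_\theta\varrho(B(\pi_\theta(z),10\rho))>\rho^{1-2\epsilon}\}\lesssim\rho^{\eta/3}.
\end{equation}
Indeed, ignore the $\rho$-squares of mass less than $\rho^3$, and sort the others into $\lesssim\log(1/\rho)$ classes of comparable mass. Ignore the classes of total mass less than $\rho^{\eta/2}$. Theorem \ref{cswz} applies to each remaining class. It gives \eqref{heavy}, since for fixed $\theta$ the projections of the points $z$ in \eqref{heavy} are covered by $\lesssim\rho^{2\epsilon-1}$ intervals of length $\rho$.

The second fact is a known flattening property of regular measures, compare \cite{RS}. For a dyadic interval $J$, let $\nu^J$ be the measure $|J|^{-\tau}\nu|_J$ rescaled to $[0,1)$.

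\begin{lemma}\label{flat}
For every $\kappa>0$ there is $c>0$ such that, for all $J$ and all $R\geq1/c$, the set $\{\zeta\in[0,R]:|\widehat{\nu^J}(\zeta)|\geq R^{-c}\}$ is covered by $R^\kappa$ unit intervals.
\end{lemma}

\begin{proof}
Otherwise we have counterexamples with $c\to0$ and $R\to\infty$. Round $\nu^J$ to $\delta\Z$, where $\delta$ is a small constant multiple of $R^{-1-c}$. This changes the Fourier transform on $[0,R]$ by at most $R^{-c}/2$. We use the notation of Section \ref{s:groups}. The rounded measure has total mass $\approx1$. By Lemma \ref{spec}, it gives mass $\gtrapprox1$ to a translate of a group $H$ with $\dim H\leq1-\kappa$. Its atoms have mass $\lesssim\delta^\tau$, and its support is upper regular with exponent $\tau$. So Lemma \ref{porous}(a) gives $\tau\leq\tau(1-\kappa)$, which is false.
\end{proof}

\subsection{Choosing a scale}
Put $\delta:=2^{-n}$, and fix a dyadic $\Delta_0\sim\delta^{(t-1)/6}$. Let $Q(z,r)$ be the dyadic $r$-square containing $z$. Discard the points $z$ with $\mu(Q(z,\Delta_0))<\Delta_0^3$, which have total mass at most $\Delta_0$. For every other $z$, choose a dyadic $\Delta(z)\in[\delta,\Delta_0]$ maximising $r\mapsto\mu(Q(z,r))/r$. Then $\Delta_0^2\lesssim\Delta(z)^{t-1}$, so $\Delta(z)\gtrsim\delta^{1/3}$.

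Split these points into $\lesssim n^2$ classes, on each of which $\Delta(z)=\Delta$ and $m/2<\mu(Q(z,\Delta))\leq m$ for fixed $\Delta$ and $m$. It suffices to prove \eqref{goal2} for the restriction $\mu'$ of $\mu$ to one class. Note that $m\lesssim\Delta^t$, that $\mu'$ charges at most $2/m$ dyadic $\Delta$-squares, and that
\begin{equation}\label{frost}
\mu'(Q)\leq m\,\ell(Q)/\Delta\qquad\text{for dyadic $Q$ with }\delta\leq\ell(Q)\leq\Delta.
\end{equation}

\subsection{The $L^2$ estimate}
Put $\kappa:=(t-1)/2$, let $c\leq\kappa$ be given by Lemma \ref{flat}, and set $\epsilon:=c(t-1)/100$. Put $\rho:=\delta/\Delta$, so that $\rho\leq\Delta$ for large $n$. Call $(z,\theta)$ \emph{good} if
\begin{align*}
\pi_\theta\mu(B(\pi_\theta(z),10\Delta))&\leq\Delta^{1-2\epsilon}\quad\text{and}\\
\pi_\theta(\mu'|_{Q(z,\Delta)})(B(\pi_\theta(z),10\delta))&\leq m\rho^{1-2\epsilon}.
\end{align*}
Apply \eqref{heavy} to $\mu$ at scale $\Delta$. By \eqref{frost}, it also applies at scale $\rho$ to the rescalings of $\mu'|_Q/m$, where $\ell(Q)=\Delta$. Hence the pairs which are not good have $\mu'\times\nu$ measure $\lesssim\Delta^{\eta/3}$.

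In each dyadic $\rho$-interval $J$ with $\nu(J)>0$, choose a point $\theta_J$. Let $\mu_J$ be the restriction of $\mu'$ to those $z$ for which $(z,\theta_J)$ is good. By averaging, the choices can be made so that
\begin{equation}\label{prune2}
\sum_J\nu(J)\|\mu'-\mu_J\|\lesssim\Delta^{\eta/3}.
\end{equation}

Fix $J$. Sort the $\Delta$-squares charged by $\mu_J$ into families $\calQ$, according to the dyadic $\Delta$-interval containing the $\pi_{\theta_J}$ image of their lower left corner. By goodness, $\#\calQ\leq2\Delta^{1-2\epsilon}/m$. Within one family, the heights $b_Q$ are distinct multiples of $\Delta$. For $|\xi|\sim\delta^{-1}$ we have
\[
\Big|\int_Je(\xi\theta(b_Q-b_{Q'}))\,d\nu(\theta)\Big|=\rho^\tau\big|\widehat{\nu^J}(\xi\rho(b_Q-b_{Q'}))\big|.
\]
For fixed $Q$, the arguments on the right are $\gtrsim1$ apart and have size $\lesssim\Delta^{-1}$. By Lemma \ref{flat} and Schur's test, \eqref{sieve} holds for $\nu'=\nu|_J$ with
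\[
M\lesssim\rho^\tau\big(\Delta^{-\kappa}+\Delta^{c+1-2\epsilon}/m\big).
\]
Next, let $Q$ be a $\Delta$-square and $|h|\leq1$. The function $\Lambda_n\pi_{\theta_J}(h\mu_J|_Q)$ has $L^1$ norm $\lesssim m$. By goodness, its $L^\infty$ norm is $\lesssim m\rho^{1-2\epsilon}/\delta$. So its squared $L^2$ norm is $\lesssim m^2\delta^{-2\epsilon}/\Delta$.

Use Lemma \ref{orth} to separate the families $\calQ$, and apply Lemma \ref{step} to each of them with $r=\Delta$ and $\theta_0=\theta_J$. There are at most $2/m$ squares and $\lesssim\rho^{-\tau}$ intervals $J$. Therefore
\begin{align*}
\sum_J\int_J\|\Lambda_n\pi_\theta\mu_J\|_2^2\,d\nu(\theta)&\lesssim\big(\Delta^{-\kappa}+\Delta^{c+1-2\epsilon}/m\big)\frac{m\delta^{-2\epsilon}}{\Delta}+\delta\\
&\lesssim\delta^{-4\epsilon}(\Delta^\kappa+\Delta^c)\lesssim\delta^{c(t-1)/10}.
\end{align*}
The functions $\Lambda_n\pi_\theta\mu_J$ have $L^1$ norm $\lesssim\delta$ outside $[-1,3]$. So Cauchy--Schwarz and \eqref{prune2} give \eqref{goal2}. This proves Theorem \ref{second}. \qed

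\end{document}
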